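\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\title{Ionization of hydrogen by non-periodic fields of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the hydrogen atom is completely ionized by every linearly polarized dipole field which is a non-zero finite sum of harmonics, whatever the amplitudes and the frequencies. The same is true for a class of band limited fields with no recurrence at all. In place of Floquet theory we use a weighted Hardy space of outgoing waves and show that no solution is both outgoing and incoming. This resembles the scheme used by Galkowski and Zworski \cite{GZ} for time dependent media with memory.
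\end{abstract}

\maketitle

\section{Introduction}

It is an old question whether an oscillating electric field of fixed strength must eventually ionize an atom. We refer to Costin--Lebowitz--Tanveer \cite{CLT} for the background. The non-perturbative theory has been built on periodicity in time, and so it does not apply even to two superposed lasers with incommensurate frequencies. Here we answer the question for hydrogen in such fields.

\subsection{Ionization without periodicity}

Fix $Z>0$ and consider, for $x\in\RR^3$,
\begin{equation}\label{eq:S}
i\partial_t\Psi=\big(-\Delta+V(x)+E(t)x_1\big)\Psi,\qquad V(x):=-Z/|x|,\qquad E=-\tfrac12\ddot a .
\end{equation}
The function $a$ is the displacement of a free classical electron in the field. We assume that
\begin{equation}\label{eq:A}
\begin{gathered}
a\in L^\infty(\RR;\RR)\ \text{ is not constant},\qquad \supp\widehat a\ \text{ is compact},\\
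\text{the entire extension of $a$ has no zeros in $\{\Im t>S_0\}$, for some $S_0\ge0$,}
\end{gathered}
\end{equation}
and that the field is never switched off:
\begin{equation}\label{eq:B}
\liminf_{t\to+\infty}\ \max_{[t,t+1]}|E|>0 .
\end{equation}
The main example is
\begin{equation}\label{eq:qp}
E(t)=\sum_{n=1}^NE_n\cos(\omega_nt+\varphi_n),\qquad 0<\omega_1<\dots<\omega_N,\quad E_N\neq0 .
\end{equation}
One can also add to the corresponding $a$ any bounded real signal with spectrum in $(-\omega_N,\omega_N)$, however large or irregular. See \S\ref{s:class}.

\begin{theo}\label{t:1}
Suppose that \eqref{eq:A} and \eqref{eq:B} hold. Then for every solution of \eqref{eq:S} with $\Psi(0)\in L^2(\RR^3)$, and every $R>0$,
\[
\lim_{t\to+\infty}\int_{|x|\le R}|\Psi(t,x)|^2\,dx=0 .
\]
\end{theo}

In particular \eqref{eq:qp} ionizes every state. There is no smallness, non-resonance or Diophantine condition, no exceptional set of phases, and no averaging in time.

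For periodic dipole fields, Yajima \cite{Y82} and Graffi--Grecchi--Silverstone \cite{GGS} showed that a weak field turns bound states into resonances. M{\o}ller--Skibsted \cite{MS} reduced ionization to the absence of Floquet eigenvalues. The results closest to ours are those of Costin--Lebowitz--Stucchio \cite{CLS} and of \cite{CLT}, both for forcing of arbitrary size. The first treats a $\delta$ potential on the line in a dipole field which is a periodic trigonometric polynomial. The second treats hydrogen with a radial, compactly supported, monochromatic forcing.

All these papers work with the Floquet operator. For incommensurate frequencies its thresholds $\omega_1\mathbb Z+\dots+\omega_N\mathbb Z$ are dense, and under \eqref{eq:A} there is no such operator. Without periodicity, ionization is known for small perturbations satisfying a Fermi golden rule condition (Soffer--Weinstein \cite{SW}, Kirr--Weinstein \cite{KW}) and for Markovian potentials (Pillet \cite{P}). We do not know of an earlier result for a deterministic non-periodic dipole field of arbitrary size.

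We take the idea of looking for a positive commutator from \cite{GZ}. There causality is encoded by a Hardy space with an exponential factor, and time dependent coefficients act by convolution in frequency. The problem is reduced to the non-existence of purely outgoing solutions. These are excluded by a positive commutator far in the complex domain, followed by the identity theorem.

Our argument has two similar parts. In \S\ref{s:constr} we show that the flow is uniformly bounded on a Hardy space in the variable $|\xi|$, and that a failure of ionization produces a solution which is both outgoing and incoming. In \S\ref{s:none} we exclude such solutions by a positive commutator at large complex time.

Some ingredients come from elsewhere. Continuation to complex time is used for the $\delta$ potential in \cite{CLS}. Complex scaling goes back to \cite{AC}, and Simon \cite{Si} used it at large angles to exclude positive eigenvalues. The convexity arguments in \S\ref{s:none} are of the kind found in \cite{AN,EKPV}.

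\subsection{Pulses}

Without \eqref{eq:B} the atom need not ionize completely, but some ionization always takes place.

\begin{theo}\label{t:2}
Suppose that \eqref{eq:A} holds and that $\Psi$ solves \eqref{eq:S}. If $\Psi(t_j^+)$ and $\Psi(t_j^-)$ converge in $L^2$ for some sequences $t_j^\pm\to\pm\infty$, then $\Psi\equiv0$.
\end{theo}

This applies, for instance, to $a(t)=c\,t^{-n}\sin^n(\varepsilon t)\cos\omega t$ with $c,\varepsilon\ne0$. An atom which is bound before such a pulse cannot be bound with probability one after it.

The method gives no rate of decay. We do not treat several electrons, other polarizations, or band limited fields for which the zeros of $a$ leave every strip.

\section{General theory}

We write $D=-i\nabla$, $D^2=-\Delta$, $D_t=-i\partial_t$ and $A=x\cdot D-\frac32i$, so that
\[
e^{i\theta A}u(x)=e^{3\theta/2}u(e^\theta x),\qquad [A,D^2]=2iD^2 .
\]
Norms without subscripts are $L^2$ norms or operator norms. Hardy's inequality $\|u/|x-x_0|\|\le2\|Du\|$ is used throughout. We put $H^k_*:=\bigcap_{\delta>0}e^{\delta\langle x\rangle}H^k(\RR^3)$.

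\subsection{The propagator}

The substitution $\Psi=\exp(\frac i2\dot ax_1-\frac i4\int_0^t\dot a^2)\phi$ turns \eqref{eq:S} into
\begin{equation}\label{eq:vel}
i\partial_t\phi=(D^2+\dot a(t)D_1+V)\phi ,
\end{equation}
and this is how we define solutions of \eqref{eq:S}. By Bernstein's inequality $\dot a$ is bounded. Hence the substitution preserves $|\Psi|$ and precompactness of sequences, and we work with \eqref{eq:vel}.

This equation has a unitary propagator $U(t,s)$, and for $g\in H^2$ the solution $U(\cdot,s)g$ lies in $C(\RR;H^2)\cap C^1(\RR;L^2)$ \cite[Theorem X.70]{RS}. For $V=0$ the propagator is
\[
U_0(t,s)=e^{-i(t-s)D^2}e^{-i(a(t)-a(s))D_1}.
\]

We recall the Strichartz estimates in $\RR^3$ \cite{KT}. For the pairs $(\infty,2)$, $(4,3)$ and $(\frac83,4)$, the $L^q_tL^r_x$ norm of a solution of the inhomogeneous free equation is bounded by the $L^2$ norm of the data plus the $L^1L^2+L^{8/5}L^{4/3}$ norm of the source. They hold for $U_0$, since these norms are invariant under translations in $x$.

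As in \cite{Y87}, write $V=V_1+V_2$ with $V_1\in L^2$ and $V_2\in L^\infty$. On a time interval of length $\tau$ we have
\[
\|V_1\phi\|_{L^{8/5}L^{4/3}}\le C\tau^{1/4}\|\phi\|_{L^{8/3}L^4},\qquad \|V_2\phi\|_{L^1L^2}\le C\tau\|\phi\|_{L^\infty L^2}.
\]
For small $\tau$ these terms can be absorbed, and Duhamel's formula gives
\begin{equation}\label{eq:short}
\|U(t,s)-U_0(t,s)\|\le C|t-s|^{1/4}.
\end{equation}

\subsection{A class of fields}\label{s:class}

Assume \eqref{eq:A}, and put $M:=\|a\|_\infty$ and $\Omega:=\max\supp\widehat a>0$. By the Paley--Wiener and Phragm\'en--Lindel\"of theorems,
\begin{equation}\label{eq:type}
|a(t)|\le Me^{\Omega|\Im t|},\qquad t\in\CC,
\end{equation}
and no bound of this form holds with a smaller exponent.

By Montel's theorem, every sequence $t_j\to+\infty$ has a subsequence along which $a(\cdot+t_j)\to a_\infty$ locally uniformly on $\CC$. If \eqref{eq:B} holds then $a_\infty$ is not constant, and Hurwitz's theorem shows that
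\begin{equation}\label{eq:hull}
a_\infty\ \text{ satisfies \eqref{eq:A}.}
\end{equation}

For an example let $a=c\cos(\Omega t+\varphi)+a_1$, where $c\neq0$ and $a_1$ is real and bounded with $\supp\widehat a_1\subset(-\Omega,\Omega)$. The first term dominates for large $\Im t$, so \eqref{eq:A} holds. All limits of translates have the same form, and so they are not constant. This gives \eqref{eq:B}, and it covers \eqref{eq:qp}.

The condition on the zeros lets us use $\log a$ as a complex time variable:

\begin{lemm}\label{l:curve}
Assume \eqref{eq:A}. There are $s_0$ and a holomorphic function $\mathbf t(\theta)$, defined for $\Re\theta>s_0$, $|\Im\theta|<\pi$, such that $a(\mathbf t(\theta))=e^\theta$. The function $\mu:=-i\mathbf t'$ satisfies
\[
\mu\to1/\Omega,\quad \mu'\to0\quad\text{as }\Re\theta\to\infty,\qquad \int_{s_0+1}^\infty|\mu'(s)|\,ds<\infty .
\]
\end{lemm}

\begin{proof}
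The function $G(t):=\log(a(t)/M)+i\Omega t$ is holomorphic in $\Im t>S_0$, and $\Re G\le0$ by \eqref{eq:type}. The Herglotz representation gives $c_0\geq0$ and a positive measure $\sigma$, with $\int\langle x\rangle^{-2}d\sigma<\infty$, such that
\[
-iG'(t)=c_0+\int\frac{d\sigma(x)}{(x+iS_0-t)^2},\qquad -\Re G(t)\geq c_0(\Im t-S_0).
\]
The exponent in \eqref{eq:type} is optimal and $a$ is real, so $c_0=0$. Hence, for large $t$ with $\Im t\geq|t|/2$,
\[
G'(t)=o(1),\qquad G(t)=o(|t|),\qquad |G''(t)|\le C\int(|x|+|t|)^{-3}d\sigma(x).
\]
The last bound is an integrable and decreasing function of $|t|$.

For large $\Re\theta$ the map $t\mapsto i\Omega^{-1}(\theta-\log M-G(t))$ is therefore a contraction of the disc $|t-i\theta/\Omega|\le|\theta|/4\Omega$. Its fixed point is $\mathbf t(\theta)$. We have $\mu=(\Omega+iG'(\mathbf t))^{-1}$, and the claims follow.
\end{proof}

\subsection{Estimates for a moving Coulomb singularity}

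The first estimate says that a heat flow hardly notices a nucleus which moves fast.

\begin{lemm}\label{l:fast}
Let $\nu\in C([0,1];\CC)$ and $q\in C^1([0,1];\RR)$ satisfy $\Re\nu\geq1/C_0$, $|\nu|\le C_0$ and $|q'|\geq v\geq1$. Suppose that $u\in C^1([0,1];H^0_*)\cap C([0,1];H^2_*)$ and
\[
|\partial_\tau u+\nu D^2u|\le C_0|u|/d_\tau,\qquad d_\tau(y):=|y-q(\tau)e_1| .
\]
Let $f$ be real valued, with $|\nabla f|\le1$ and $\liminf_{y\to\infty}f(y)/|y|>0$. Then, with $C$ depending only on $C_0$,
\[
\|e^{-f}(u(1)-e^{-\Theta D^2}u(0))\|\le Cv^{-1/7}\|e^{-f}u(0)\|,\qquad\Theta:=\int_0^1\nu .
\]
\end{lemm}

\begin{proof}
For $0\le\tau<\tau'\le1$ put $\sigma=\tau'-\tau$ and $G_{\tau',\tau}=\exp(-D^2\int_\tau^{\tau'}\nu)$. Its convolution kernel $G$ satisfies
\begin{equation}\label{eq:gauss}
e^{|y|}\big(|G(y)|+\sigma^{1/2}|\nabla G(y)|\big)\le C\sigma^{-3/2}e^{-c|y|^2/\sigma}.
\end{equation}
Let $\|\varphi\|=1$ and $\varphi_\tau:=e^fG_{\tau',\tau}^*e^{-f}\varphi$. If $\mathcal M$ is the Hardy--Littlewood maximal operator, then \eqref{eq:gauss} gives
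\[
\|\varphi_\tau/d_\tau\|\le2\|D\varphi_\tau\|\le C\sigma^{-1/2},\qquad\|\varphi_\tau\|_\infty\le C\sigma^{-3/4},\qquad|\varphi_\tau|\le C\mathcal M\varphi .
\]
By Duhamel's formula,
\[
|\langle e^{-f}(u(\tau')-G_{\tau',0}u(0)),\varphi\rangle|\le C_0\int_0^{\tau'}\|e^{-f}u(\tau)\|\,\|\varphi_\tau/d_\tau\|\,d\tau .
\]
The first bound on $\varphi_\tau$ and Gronwall's lemma give $\|e^{-f}u(\tau)\|\le C\|e^{-f}u(0)\|$.

It remains to estimate $\int_0^1\|\varphi_\tau/d_\tau\|\,d\tau$ for $\tau'=1$. The times with $\sigma\le h$ contribute at most $Ch^{1/2}$. For $\sigma\geq h$, the region $d_\tau\le r$ contributes at most $Ch^{-3/4}r^{1/2}$. For each $y$ we have $\int\one_{d_\tau>r}\,d_\tau^{-2}\,d\tau\le4/(rv)$, so the remaining region contributes at most $C(rv)^{-1/2}\|\mathcal M\varphi\|$. We take $h=v^{-2/7}$ and $r=v^{-5/7}$.
\end{proof}

The second estimate holds for any motion. Its proof uses Strichartz estimates on frequency dependent time intervals, as in \cite{BGT}.

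\begin{lemm}\label{l:str}
Let $I$ be a bounded open interval and $\mathcal T=\partial_\alpha-ib(\alpha)D^2$, where $b$ is continuous and $1/C_0\le b\le C_0$. Let $z:I\to\RR^3$ be continuous and $0<\varepsilon<1$. For $w\in C^1_{\rm c}(I;L^2)\cap C(I;H^2)$, with norms in $L^2(I\times\RR^3)$,
\[
\|w/|y-z(\alpha)|\|\le C\varepsilon^{1/8}(\|\mathcal Tw\|+\|Dw\|)+C\varepsilon^{-1}\|w\|,
\]
where $C$ depends only on $C_0$.
\end{lemm}

\begin{proof}
After a change of the variable $\alpha$ we can assume that $b=1$. We extend $w$ by zero. Let $w_N$, $N=1,2,4,\dots$, be its inhomogeneous Littlewood--Paley pieces in $y$.

An interval $J$ of length $1/N$ contains a point at which $\|w_N(\alpha)\|\le N^{1/2}\|w_N\|_{L^2(J;L^2)}$. The Strichartz estimate started from that point gives
\[
\|w_N\|_{L^4(J;L^3)}\le CN^{-1/2}\big(N\|w_N\|_{L^2(J;L^2)}+\|\mathcal Tw_N\|_{L^2(J;L^2)}\big).
\]
Passing to $L^2(J;L^8)$ gains $N^{-1/4}$ by H\"older's inequality and loses $N^{5/8}$ by Bernstein's inequality. The total factor is $N^{-1/8}$. We sum the squares over $J$, and then sum over $N$, to get
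\[
\|w\|_{L^2L^8}\le C(\|\mathcal Tw\|+\|Dw\|+\|w\|).
\]
The lemma follows, since $\|\one_{|y|<\varepsilon}/|y|\|_{L^{8/3}}=C\varepsilon^{1/8}$.
\end{proof}

\section{Outgoing and incoming solutions}

This section proves Theorem \ref{t:1}. We begin with the spaces which distinguish outgoing from incoming waves.

\subsection{Complex scaling and Hardy spaces}\label{s:hardy}

With the unitary Fourier transform, put
\[
\tilde u(\rho,\vartheta):=e^{3\rho/2}\widehat u(e^\rho\vartheta),\qquad\rho\in\RR,\ \ \vartheta\in\mathbb S^2 .
\]
This identifies $L^2(\RR^3)$ with $L^2(\RR;L^2(\mathbb S^2))$. The dilation $e^{i\theta A}$ becomes $\tilde u(\rho)\mapsto\tilde u(\rho-\theta)$. For complex $\rho$ we write $\kappa=e^\rho$ and $k=|\kappa|$. We fix
\[
\alpha_0:=3\pi/8,\qquad p:=5/4,\qquad\Sigma_\pm:=\{0<\mp\Im\rho<\alpha_0\},
\]
and note that $\pi/3<\alpha_0$ and $p\alpha_0<\pi/2$.

Let $\mathcal H(\Sigma)$ be the Hardy space of a horizontal strip $\Sigma$. It consists of holomorphic $L^2(\mathbb S^2)$-valued functions whose $L^2$ norms on horizontal lines are bounded. They have boundary values on both edges, and the supremum of these norms is attained on an edge.

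Standard complex scaling uses $\mathcal H(\Sigma_+)$ as the space of outgoing waves. The bound states of hydrogen accumulate at $k=0$, and to accommodate all of them at once we insert an exponential factor. For $\Lambda>0$ put
\[
m_\pm(\rho):=\exp(\pm i\Lambda e^{-p\rho}),\qquad|m_\pm(r\mp i\beta)|=\exp(-\Lambda e^{-pr}\sin p\beta),
\]
and define
\begin{gather*}
\mathscr H_\pm:=\{u\in L^2:\ m_\pm\tilde u\in\mathcal H(\Sigma_\pm)\},\qquad\Gamma_\pm u:=(m_\pm\tilde u)(\cdot\mp i\alpha_0),\\
\|u\|_\pm:=\max(\|u\|,\|\Gamma_\pm u\|).
\end{gather*}
Closed balls of $\mathscr H_\pm$ are weakly closed in $L^2$. Bounded holomorphic functions on $\Sigma_\pm$ act on $\mathscr H_\pm$ by multiplication. The space $\mathscr X:=\mathscr H_+\cap\mathscr H_-$ is dense in $L^2$.

Let $u\in\mathscr X$ and $\Lambda'=\Lambda\tan p\alpha_0$. We have $|\exp(-\Lambda'e^{-p\rho})|\le|m_\pm|$ on $\Sigma_\pm$. Hence $\exp(-\Lambda'e^{-p\rho})\tilde u$ lies in the Hardy spaces of both strips, and so in that of $\{|\Im\rho|<\alpha_0\}$. In particular $\tilde u$ is holomorphic there, and
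\begin{equation}\label{eq:three}
\|u\|_{\mathscr X}\le C\big(\|\one_{|D|\le1}u\|+\|\Gamma_+u\|+\|\Gamma_-u\|\big).
\end{equation}

We write $V=-Z|D|\mathcal Q$, where $\mathcal Q:=|D|^{-1}|x|^{-1}$ is bounded on $L^2$.

\begin{lemm}\label{l:Q}
The operator $\mathcal Q$ is bounded on $\mathscr H_\pm$. There are $C,c>0$, independent of $\Lambda$, such that for every bounded continuous $\varphi\geq0$,
\[
\|\varphi(k)\Gamma_\pm\mathcal Qu\|\le C\|u\|_\pm\int_0^{\alpha_0}(1+|\log\eta|)\sup_{k>0}\big(\varphi(k)e^{-c\Lambda\eta k^{-p}}\big)\,d\eta .
\]
\end{lemm}

\begin{proof}
We take the upper sign. On the Fourier side $|x|^{-1}$ is convolution with $(2\pi^2|\xi|^2)^{-1}$. Hence $\mathcal Q$ is convolution in $\rho$ with the operator $Q(\zeta)$ on $L^2(\mathbb S^2)$ whose kernel is
\[
\frac{e^{-\zeta/2}}{4\pi^2(\cosh\zeta-\cos\gamma)},\qquad\cos\gamma=\vartheta\cdot\vartheta',\ \ 0\le\gamma\le\pi .
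\]
It is holomorphic for $\Re\zeta\neq0$.

Fix a small $\delta_0>0$, and suppose that $|\Im\zeta|\le\alpha_0$ and $|\Re\zeta|\geq\delta_0|\Im\zeta|$. Then
\[
|\cosh\zeta-\cos\gamma|=2\,|\sinh\tfrac12(\zeta+i\gamma)\sinh\tfrac12(\zeta-i\gamma)|\geq c(|\zeta|^2+\gamma^2).
\]
By Schur's test, $\|Q(\zeta)\|\le C(1+|\log|\zeta||)$ for $|\zeta|\le1$, and $\|Q(\zeta)\|\le Ce^{-|\zeta|/2}$ for $|\zeta|\geq1$.

It is enough to prove the estimate when $\tilde u$ lies in the unweighted Hardy space of a larger strip. Indeed, such $u$ are dense in $\mathscr H_+$: multiply by $\exp(-\varepsilon e^{-2\rho-i\alpha_0})$, and then convolve with a narrow Gaussian in $\rho$.

For such $u$ and $\rho=r-i\alpha_0$ we have
\[
\widetilde{\mathcal Qu}(\rho)=\int_{\RR-i\alpha_0}Q(\rho-\rho')\tilde u(\rho')\,d\rho'.
\]
We deform the contour, keeping the point $\rho$ fixed. The new contour consists of the real half-lines $|\rho'-r|\geq\delta_0\alpha_0$ and the two segments
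\[
\rho'=\rho+\eta(i\pm\delta_0),\qquad 0<\eta<\alpha_0 .
\]
The bounds on $Q$ hold in the region swept out. If $\delta_0$ is small, concavity of the sine gives
\[
e^{p\delta_0\eta}\sin p(\alpha_0-\eta)\le\sin p\alpha_0-c\eta .
\]
Thus on the segments $|m_+(\rho)|\le e^{-c\Lambda\eta k^{-p}}|m_+(\rho')|$, where $k=e^r$. Minkowski's inequality in $\eta$ gives the stated bound for their contribution.

The half-lines contribute at most $C\|u\|\sup_k\varphi(k)e^{-c\Lambda\alpha_0k^{-p}}$, by Young's inequality, and this obeys the same bound. Taking $\varphi=1$ shows that $\mathcal Q$ is bounded on $\mathscr H_+$.
\end{proof}

\subsection{Construction of a non-radiating solution}\label{s:constr}

For large $\Lambda$ the flow is uniformly bounded on $\mathscr H_+$ in the future and on $\mathscr H_-$ in the past. In the limit only the $L^2$ norm of the data is remembered.

\begin{prop}\label{p:bound}
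There is $\Lambda$, depending only on $Z$, $\|a\|_\infty$ and $\|\dot a\|_\infty$, with the following property. For $g\in\mathscr H_\pm$ there is a bounded function $\varepsilon_g$, tending to $0$ at infinity, such that
\[
\|U(t,s)g\|_\pm\le2\|g\|+\varepsilon_g(|t-s|)\qquad\text{for }\pm(t-s)\geq0 .
\]
\end{prop}

\begin{proof}
We take the upper sign; the other case is the same. Let $\tau=t-s\geq0$. The operator $U_0(t,s)$ multiplies $\tilde u$ by
\[
\exp\big(-i\tau\kappa^2-i(a(t)-a(s))\kappa\vartheta_1\big).
\]
Since $|a(t)-a(s)|\le C\tau^{1/2}$, this function is uniformly bounded on $\Sigma_+$. On $\Im\rho=-\alpha_0$ it is bounded by $Ce^{-c\tau k^2}$.

Put $J_\epsilon=(1+\epsilon|D|)^{-1}$ and $V_\epsilon=J_\epsilon VJ_\epsilon=-Z|D|J_\epsilon\mathcal QJ_\epsilon$. This operator is bounded and self-adjoint on $L^2$. It is bounded on $\mathscr H_+$ by Lemma \ref{l:Q}. Let $U_\epsilon$ be the propagator with $V_\epsilon$ in place of $V$. The Dyson series shows that $u(t)=U_\epsilon(t,s)g$ is continuous with values in $\mathscr H_+$, and $\|u(t)\|=\|g\|$.

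We apply $\Gamma_+$ to Duhamel's formula and use Lemma \ref{l:Q} with $\varphi=ke^{-c\tau k^2}$. Since $|1+\epsilon\kappa|\geq1$, we obtain, uniformly in $\epsilon$,
\begin{equation}\label{eq:volt}
\|u(t)\|_+\le\|g\|+C\|e^{-c(t-s)k^2}\Gamma_+g\|+\int_s^tK(t-t')\|u(t')\|_+\,dt',
\end{equation}
where
\[
K(\tau)=C\int_0^{\alpha_0}(1+|\log\eta|)\sup_{k>0}ke^{-c\tau k^2-c\Lambda\eta k^{-p}}\,d\eta .
\]
From $e^{-x}\le\min(1,x^{-9/10})$ we get
\[
K(\tau)\le C\min(\tau^{-1/2},\Lambda^{-9/10}\tau^{-17/16}).
\]
We fix $\Lambda$ so large that $\int_0^\infty K\le\frac12$. The second term on the right of \eqref{eq:volt} is bounded and tends to $0$ as $t-s\to\infty$. Iterating \eqref{eq:volt} gives the estimate for $U_\epsilon$, with $\varepsilon_g$ independent of $\epsilon$ and $s$.

Finally $V_\epsilon\to V$ strongly as operators $H^2\to L^2$. By Duhamel's formula $U_\epsilon(t,s)\to U(t,s)$ strongly, and the estimate passes to the limit.
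\end{proof}

We fix this $\Lambda$. The remaining ingredient is the next proposition, whose proof occupies \S\ref{s:none}. It holds for every $\Lambda>0$.

\begin{prop}\label{p:none}
Assume \eqref{eq:A}. If $\phi(t)=U(t,0)\phi_0$ satisfies $\sup_{t\in\RR}\|\phi(t)\|_{\mathscr X}<\infty$, then $\phi_0=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:1}]
{\bf Weak decay.} We first show that $U(t,0)\to0$ weakly as $t\to+\infty$. Let $t_j\to+\infty$. Passing to a subsequence, we can assume that $U(t_j,0)\to T$ in the weak operator topology and that $a(\cdot+t_j)\to a_\infty$, as in \eqref{eq:hull}. We must show that $T=0$.

Let $U_\infty$ be the propagator for $a_\infty$. Duhamel's formula shows that $U(t+t_j,t_j)\to U_\infty(t,0)$ strongly. These operators are unitary, so the adjoints converge strongly as well. Hence
\begin{equation}\label{eq:weak}
U(t+t_j,0)\to U_\infty(t,0)T\quad\text{weakly, for every }t\in\RR .
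\end{equation}
Let $f\in\mathscr H_-$, and put $\phi(t):=U_\infty(t,0)TT^*f$.

By Proposition \ref{p:bound} and \eqref{eq:weak}, $\|U_\infty(t,0)Tg\|_+\le2\|g\|$ for $g\in\mathscr H_+$. By density this holds for all $g\in L^2$. Taking $g=T^*f$ gives $\|\phi(t)\|_+\le2\|f\|$.

For fixed $t'$, the vectors $U(t',t_j)f=U(t',0)U(t_j,0)^*f$ converge weakly to $U(t',0)T^*f$. Proposition \ref{p:bound} with the lower sign gives
\[
\|U(t',0)T^*f\|_-\le2\|f\|\qquad\text{for all }t'\in\RR .
\]
We now put $t'=t+t_j$ and use \eqref{eq:weak}. This gives $\|\phi(t)\|_-\le2\|f\|$.

Proposition \ref{p:none}, applied to $a_\infty$, shows that $TT^*f=0$. Since $\mathscr H_-$ is dense, $T=0$.

{\bf Local decay.} We claim that for $\tau,R'>0$,
\begin{equation}\label{eq:smooth}
\|e^{-i\tau D^2}u\|_{C^1(\{|x|\le R'\})}\le C_{\tau,R'}\|u\|_+ .
\end{equation}
To see this, write
\[
e^{-i\tau D^2}u(x)=(2\pi)^{-3/2}\int_\RR\int_{\mathbb S^2}e^{-i\tau\kappa^2+i\kappa\vartheta\cdot x}e^{3\rho/2}\tilde u(\rho,\vartheta)\,d\vartheta\,d\rho .
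\]
We deform the half-line $\rho\geq0$ to the segment $[0,-i\pi/4]$ followed by $-i\pi/4+[0,\infty)$. The first exponential is bounded in the region swept out, so the deformation is justified by inserting $(1+\epsilon\kappa)^{-2}$ and letting $\epsilon\to0$.

In that region $|m_+|\geq e^{-\Lambda}$. On the segment $\|\tilde u(-i\beta)\|\le C\beta^{-1/2}\|u\|_+$. On the new half-line the first exponential is bounded by $e^{-\tau k^2+R'k}$. This proves \eqref{eq:smooth}.

By density it suffices to prove the theorem for data $g\in\mathscr H_+$. Fix $\tau>0$. As $t\to+\infty$, the vectors $u_t:=U(t-\tau,0)g$ are bounded in $\mathscr H_+$ and tend to $0$ weakly in $L^2$. By \eqref{eq:smooth} and the Arzel\`a--Ascoli theorem, $e^{-i\tau D^2}u_t\to0$ locally uniformly. Since $a$ is bounded, the same is true of $U_0(t,t-\tau)u_t$. Now \eqref{eq:short} gives
\[
\limsup_{t\to+\infty}\|\one_{|x|\le R}U(t,0)g\|\le C\tau^{1/4}\|g\| ,
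\]
and $\tau$ is arbitrary.
\end{proof}

\subsection{Non-existence of non-radiating solutions}\label{s:none}

We now prove Proposition \ref{p:none}. Suppose that $\phi_0\neq0$. We continue $\phi$ to complex times at which the nucleus, seen from a freely oscillating electron, escapes to infinity. There $\phi$ solves a heat equation, and we show that it grows too slowly to be non-zero.

\medskip\noindent{\bf Step 1: $\phi$ is entire with values in $\mathscr X$.}
The function $\phi$ is bounded and weakly continuous in $\mathscr X$. Choose $\chi\in C_{\rm c}^\infty((-1,1))$ with $\sum_{n\in\mathbb Z}\chi(\cdot-n)=1$, and put
\[
\phi_n:=\chi(D_t-n)\phi,\qquad M_n:=\sup_t\|\phi_n(t)\|_{\mathscr X}\le C .
\]
Multiplication by $\dot a$ is a convolution in frequency, which moves frequencies by at most $\Omega$. Hence, for an integer $L\geq\Omega+1$, \eqref{eq:vel} gives
\[
(D_t+D^2)\phi_n=|D|F_n,\qquad F_n:=\chi(D_t-n)\big(Z\mathcal Q-\dot aD_1|D|^{-1}\big)\sum_{|j-n|\le L}\phi_j .
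\]
The operator $D_1|D|^{-1}$ is multiplication by $\vartheta_1$. So Lemma \ref{l:Q} gives
\[
\sup_t\|F_n(t)\|_{\mathscr X}\le C\max_{|j-n|\le L}M_j .
\]

By analytic continuation, $(D_t+\kappa^2)\tilde\phi_n=\kappa\tilde F_n$ holds on $\Im\rho=\pm\alpha_0$ as well as on $\RR$. On these two lines, and for real $\rho\le0$, we have
\[
|\omega+\kappa^2|\geq c(|n|+k^2)\qquad\text{for }\omega\in\RR,\ |\omega-n|\le2,\ |n|\text{ large}.
\]
Let $\chi_1\in C^\infty_{\rm c}((-2,2))$ equal $1$ near $[-1,1]$. The multiplier $\chi_1(\omega-n)\kappa/(\omega+\kappa^2)$ and its first two $\omega$-derivatives are $\mathcal O(|n|^{-1/2})$, uniformly in $k$. Its convolution kernel in $t$ is therefore bounded by $C|n|^{-1/2}\langle t\rangle^{-2}$. Together with \eqref{eq:three} this gives
\[
M_n\le C|n|^{-1/2}\max_{|j-n|\le L}M_j\qquad\text{for large }|n| .
\]
Iteration shows that $M_n$ decays faster than any exponential. Each $\phi_n$ is entire, with $\|\phi_n(t)\|_{\mathscr X}\le CM_ne^{(|n|+2)|\Im t|}$. Hence $\phi=\sum\phi_n$ is entire.

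\medskip\noindent{\bf Step 2: the equations at complex time.}
Let $u\in\mathscr X$ and $\rho_0\in\RR$. For real $\theta$, the function $e^{i\theta A}u$ is the sum of two terms. The first is the function whose transform is $\one_{\rho>\rho_0}\tilde u(\rho-\theta)$. The second is
\[
(2\pi)^{-3/2}\int_{-\infty}^{\rho_0-\theta}\int_{\mathbb S^2}\exp(ie^{\rho+\theta}\vartheta\cdot x)\,e^{3(\rho+\theta)/2}\,\tilde u(\rho,\vartheta)\,d\vartheta\,d\rho .
\]
Both continue holomorphically to $|\Re\theta|<1$, $|\Im\theta|<\alpha_0$. The first takes values in $L^2$. In the second we integrate along $\RR$ up to $\rho_0$ and then along a segment. This gives a function which is $\mathcal O(\exp(Ce^{\rho_0}|x|))\|u\|_{\mathscr X}$, locally uniformly in $\theta$, with $C$ an absolute constant.

Since $\rho_0$ is arbitrary, $\Phi(\theta,t):=e^{i\theta A}\phi(t)$ is holomorphic in $\theta$ and $t\in\CC$ with values in $H^0_*$. By analytic continuation from real $(\theta,t)$ it satisfies, in the sense of distributions,
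\[
\partial_\theta\Phi=iA\Phi,\qquad i\partial_t\Phi=(e^{-2\theta}D^2+e^{-\theta}\dot aD_1+e^{-\theta}V)\Phi .
\]
Multiplication by $V$ maps $L^2\to H^{-1}$ and $H^1\to L^2$. So two applications of elliptic regularity show that $\Phi$ is holomorphic with values in $H^2_*$.

With $\mathbf t$ from Lemma \ref{l:curve}, define for large $s$ and $|\alpha|\le\pi/3$
\[
\psi(s,\alpha)(y):=\Phi\big(i\alpha,\mathbf t(s+i\alpha)\big)(y+e^se_1).
\]
This is a complex version of the Kramers--Henneberger frame. The function $\psi$ is continuous in $H^2_*$ and $C^1$ in $H^1_*$. Since $\dot a(\mathbf t)\mathbf t'=e^{s+i\alpha}$, the terms containing $D_1$ cancel, and
\begin{equation}\label{eq:two}
\begin{gathered}
\partial_s\psi=\mu P\psi,\qquad(\partial_\alpha+A)\psi=i\mu P\psi,\\
P:=e^{-2i\alpha}D^2+e^{-i\alpha}V(y+e^se_1),\qquad\mu=\mu(s+i\alpha).
\end{gathered}
\end{equation}
Here $A$ acts in $y$. Note that $\psi(s,0)$ is a real translate of $\phi(\mathbf t(s))$, so it lies in $L^2$.

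\medskip\noindent{\bf Step 3: bounds on the edges.}
Let $3\pi/10\le|\alpha|\le\pi/3$. Then $\nu=-\mu e^{-2i\alpha}$ has real part bounded below by a positive constant for large $s$. Lemma \ref{l:fast} applies to the first equation in \eqref{eq:two} on $[s,s+1]$, with $v=e^s$ and $f=\delta|y|$, $0<\delta\le1$.

The operator $e^{-f}e^{-\Theta D^2}e^f$ differs from the contraction $e^{-\Theta D^2}$ by $\mathcal O(\delta)$, by \eqref{eq:gauss} and Schur's test. Hence
\[
\|e^{-\delta|y|}\psi(s+1,\alpha)\|\le(1+C\delta+Ce^{-s/7})\|e^{-\delta|y|}\psi(s,\alpha)\| .
\]
Iterating, we obtain, with $C$ independent of $\delta$,
\begin{equation}\label{eq:edge}
\|e^{-\delta|y|}\psi(s,\alpha)\|\le C_\delta e^{C\delta s},\qquad 3\pi/10\le|\alpha|\le\pi/3 .
\end{equation}

\medskip\noindent{\bf Step 4: the positive commutator.}
We carry \eqref{eq:edge} over to $\alpha=0$ along the arcs $s=S-\alpha^2$, for large $S$. Put
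\[
u(\alpha):=\exp(-\delta e^{i\alpha}|y|)\,\psi(S-\alpha^2,\alpha).
\]
The weight commutes with $\partial_\alpha+A$. Conjugating $D^2$ by it produces terms bounded pointwise by $C\delta(|Du|+|u|/|y|+|u|)$. Thus \eqref{eq:two} gives
\[
\big(\partial_\alpha+A-(b_1+ib_2)D^2\big)u=Wu,\qquad b_1+ib_2:=(i-2\alpha)\mu e^{-2i\alpha},
\]
where $b_1,b_2$ are real and, for each $\alpha$,
\begin{equation}\label{eq:W}
\|Wu\|\le C\|u/|y+e^{S-\alpha^2}e_1|\|+C\delta(\|Du\|+\|u\|).
\end{equation}
By Lemma \ref{l:curve}, as $S\to\infty$,
\[
\Omega b_2\to\cos2\alpha+2\alpha\sin2\alpha,\qquad\Omega(b_1'+2b_2)\to2\cos2\alpha+8\alpha\sin2\alpha,
\]
uniformly for $|\alpha|\le\pi/3$. Both limits are positive there. This is clear for $|\alpha|\le\pi/4$. For $\pi/4\le|\alpha|\le\pi/3$ we have $\cos2\alpha\geq-\frac12$ and $\alpha\sin2\alpha>\frac12$.

Choose $\chi_2\in C_{\rm c}^\infty((-\pi/3,\pi/3))$ equal to $1$ for $|\alpha|\le3\pi/10$, and put
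\[
w:=\chi_2e^{\lambda\alpha^2/2}u,\qquad\mathcal S:=A-b_1D^2-\lambda\alpha,\qquad\mathcal T:=\partial_\alpha-ib_2D^2 .
\]
Then $(\mathcal S+\mathcal T)w=Ww+\chi_2'e^{\lambda\alpha^2/2}u$. On $L^2_{\alpha,y}$ the operator $\mathcal S$ is symmetric, $\mathcal T$ is antisymmetric, and
\[
[\mathcal S,\mathcal T]=(b_1'+2b_2)D^2+\lambda .
\]
Therefore, for all large $S$,
\begin{equation}\label{eq:carl}
\|(\mathcal S+\mathcal T)w\|^2\geq\|\mathcal Tw\|^2+c\|Dw\|^2+\lambda\|w\|^2 .
\end{equation}
This holds for test functions. It extends to our $w$, because $\partial_\alpha w$, $D^2w$ and $\langle y\rangle Dw$ are square integrable.

On the other hand, \eqref{eq:W} and Lemma \ref{l:str} give
\[
\|Ww\|^2\le C(\varepsilon^{1/4}+\delta^2)(\|\mathcal Tw\|^2+\|Dw\|^2)+C\varepsilon^{-2}\|w\|^2 .
\]
We take $\varepsilon$ and $\delta$ small and then $\lambda$ large, all independently of $S$, and absorb this term in \eqref{eq:carl}. Since $\partial_\alpha\|w(\alpha)\|^2=2\Re\langle\mathcal Tw(\alpha),w(\alpha)\rangle$, we conclude that
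\[
\|u(0)\|^2\le2\|\mathcal Tw\|\|w\|\le C\int_{3\pi/10\le|\alpha|\le\pi/3}\|u(\alpha)\|^2\,d\alpha .
\]
On the right $\cos\alpha\geq\frac12$, so \eqref{eq:edge} applies with $\delta/2$. Thus, for all small $\delta>0$,
\begin{equation}\label{eq:mid}
\|e^{-\delta|y|}\psi(s,0)\|\le C_\delta e^{C\delta s}.
\end{equation}

\medskip\noindent{\bf Step 5: removing the weight.}
The zeros of the entire function $\phi$ are isolated. So we can choose a large $s_1$ such that
\[
\psi_n:=\psi(s_1+n,0)\neq0\qquad\text{for all }n\geq0 .
\]
We claim that
\begin{equation}\label{eq:sub}
\|\psi_n\|\le C_\varepsilon e^{\varepsilon n}\qquad\text{for every }\varepsilon>0 .
\end{equation}
For $R\geq1$ let $f(y):=(R^2+|y|^2)^{1/2}-R$. Then
\[
|\nabla f|\le1,\qquad|\nabla^2f|\le1/R,\qquad f\geq\delta|y|-\delta^2R\quad(0<\delta\le1),
\]
and $f$ decreases pointwise to $0$ as $R\to\infty$. Put $u_n:=e^{-f}\psi_n$. By \eqref{eq:mid},
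\begin{equation}\label{eq:oR}
\max_{n\le R}\|u_n\|\le e^{o(R)},\qquad R\to\infty .
\end{equation}
For $\alpha=0$ the first equation in \eqref{eq:two} is a heat equation in the direction of decreasing $s$. Put $\Theta_n:=\int_{s_1+n-1}^{s_1+n}\mu(s)\,ds$ and $T_n:=e^{-f}e^{-\Theta_nD^2}e^f$. Lemma \ref{l:fast} gives
\begin{equation}\label{eq:step}
\|u_{n-1}-T_nu_n\|\le Ce^{-n/7}\|u_n\| .
\end{equation}
Here and below the constants do not depend on $R$. By Schur's test, $\|T_n\|\le C$ and $\|T_n-T_{n+1}\|\le C|\Theta_n-\Theta_{n+1}|$. By Lemma \ref{l:curve}, the sequence $\varepsilon_n:=e^{-n/7}+|\Theta_n-\Theta_{n+1}|$ is summable.

The operators $T_n$ are almost normal:
\begin{equation}\label{eq:normal}
\|T_n^*T_n-T_nT_n^*\|\le C/R .
\end{equation}
Indeed, let $G$ be the convolution kernel of $e^{-\Theta_nD^2}$, which is even. The two products have the kernels $\int\overline{G(z-y)}\,G(z-y')e^{h_\pm}dz$, where
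\[
h_+=f(y)+f(y')-2f(z),\qquad h_-=2f(y+y'-z)-f(y)-f(y').
\]
For the second product we substituted $z\mapsto y+y'-z$. We have
\[
|h_\pm|\le|z-y|+|z-y'|,\qquad|h_+-h_-|\le2|z-y||z-y'|/R,
\]
and Schur's test gives \eqref{eq:normal}.

Let $T=T_{n+1}$ and $u=u_{n+1}/\|u_{n+1}\|$. By \eqref{eq:normal},
\[
\|Tu\|^4\le\|T^*Tu\|^2\le\|T^2u\|^2+C/R .
\]
By \eqref{eq:step}, $Tu$ and $T^2u$ are within $C\varepsilon_n$ of $u_n/\|u_{n+1}\|$ and $u_{n-1}/\|u_{n+1}\|$, respectively. For $r_n:=\|u_{n-1}\|^2/\|u_n\|^2$ this gives $r_{n+1}^2\le r_nr_{n+1}+C(\varepsilon_n+1/R)$. Hence
\begin{equation}\label{eq:mono}
r_{n+1}\geq\tfrac12\quad\Longrightarrow\quad r_n\geq r_{n+1}-C(\varepsilon_n+1/R).
\end{equation}

Fix a large $n$ and a small $\eta>0$. As $R\to\infty$ we have $\|u_n\|\to\|\psi_n\|>0$. So \eqref{eq:oR} gives $\prod_{n<j\le\eta R}r_j\geq e^{-o(R)}$. For large $R$ there is therefore some $j\in(n,\eta R]$ with $r_j\geq1-\eta$. Applying \eqref{eq:mono} downwards from $j$ gives
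\[
r_{n+1}\geq1-C\eta-C\sum_{l>n}\varepsilon_l .
\]
We let $R\to\infty$ and then $\eta\to0$, and obtain
\[
\|\psi_n\|^2\geq\Big(1-C\sum_{l>n}\varepsilon_l\Big)\|\psi_{n+1}\|^2 .
\]
This proves \eqref{eq:sub}.

\medskip\noindent{\bf Step 6: conclusion.}
Letting $R\to\infty$ in \eqref{eq:step} gives
\[
\|\psi_{n-1}-e^{-\Theta_nD^2}\psi_n\|\le Ce^{-n/7}\|\psi_n\| .
\]
The operators $e^{-\Theta_nD^2}$ are contractions, and $\Re\Theta_n\geq c>0$. Hence, for $N>n$ and $\eta>0$,
\[
\|\one_{|D|\geq\eta}\psi_n\|\le e^{-c\eta^2(N-n)}\|\psi_N\|+C\sum_{j>n}e^{-j/7}\|\psi_j\| .
\]
By \eqref{eq:sub}, the series converges and the first term tends to $0$ as $N\to\infty$. Letting $\eta\to0$ afterwards gives
\[
\|\psi_n\|\le C\sum_{j>n}e^{-j/7}\|\psi_j\| .
\]
Thus $B_n:=\sup_{j\geq n}\|\psi_j\|$ is finite, and $B_n\le Ce^{-n/7}B_n$. So $\psi_n=0$ for large $n$. This contradicts the choice of $s_1$ and proves Proposition \ref{p:none}. \qed

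\section{Proof of Theorem \ref{t:2}}

Let $\phi$ be the corresponding solution of \eqref{eq:vel}. Passing to subsequences, we can assume that $\phi(t_j^\pm)\to g_\pm$ in $L^2$. Then $\|g_\pm\|=\|\phi(0)\|$.

Fix $t\in\RR$ and $g\in\mathscr H_+$. Since $t-t_j^-\to+\infty$, Proposition \ref{p:bound} shows that every weak limit point $h$ of $U(t,t_j^-)g$ satisfies $\|h\|_+\le2\|g\|$. Since $\phi(t)=U(t,t_j^-)\phi(t_j^-)$, we also have $\|h-\phi(t)\|\le\|g-g_-\|$. Letting $g\to g_-$ in $L^2$ gives
\[
\|\phi(t)\|_+\le2\|\phi(0)\| .
\]
The same argument with $t_j^+$ gives $\|\phi(t)\|_-\le2\|\phi(0)\|$. Both bounds hold for all $t$, so Proposition \ref{p:none} shows that $\phi\equiv0$. \qed

\end{document}
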